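# Relative K-polystability and uniqueness of extremal metrics on log terminal varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stoppa and Székelyhidi proved that a polarised manifold with an extremal metric is K-polystable relative to a maximal torus. We prove this for singular extremal metrics of bounded volume density on arbitrary polarised klt varieties, relative to any torus of isometries containing the extremal field. We also prove uniqueness modulo automorphisms, reductivity, and coercivity of the relative Mabuchi functional. The main tool is a strict convexity theorem for the K-energy that requires no regularity.

## 1. Introduction

### Previous results

For smooth varieties, the theorem of Stoppa–Székelyhidi [SS] has been strengthened considerably.

- Berman–Berndtsson [BB] proved convexity of the K-energy and uniqueness of extremal metrics.
- Berman–Darvas–Lu [BDL] showed that a cscK metric forces coercivity and K-polystability. Chen–Cheng [CC] obtained existence from coercivity.
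- Boucksom–Jonsson [BJ] proved a Yau–Tian–Donaldson correspondence for weighted extremal metrics with any prescribed compact symmetry group. Trusiani [T] obtained the uniform version for ordinary test configurations.

The klt case is raised as a problem in [BJ]. There, the implication from metrics to K-polystability is known for Kähler–Einstein metrics, by Berman [B1] and Odaka [O]. For a general polarisation, the following is known.

- The K-energy is convex [PTT, BJT], and a lower bound for it gives K-semistability [BHJ2].
- Coercivity is equivalent to uniform K-stability, by Fang–Han–Xia [FHX].
- Coercivity implies the existence of a singular cscK metric, by Liu [Liu], following [PTT, BJT, PT].

To my knowledge, the implications from existence to uniqueness, coercivity and K-polystability were open on klt varieties. The smooth proofs use elliptic theory on a compact manifold, which is not available on the regular locus. We prove these implications by a different method.

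### New results

Let $X$ be a normal complex projective variety of dimension $n$ with klt singularities, $X^\circ$ its regular locus, and $L$ an ample line bundle. Let $T\subset \operatorname{Aut}(X,L)$ be any compact torus, possibly trivial. Let $G$ be the identity component of its centraliser in $\operatorname{Aut}(X,L)$.

Write $dd^c=i\partial\bar\partial$. Fix a $T$-invariant Fubini–Study metric on $L$, with curvature $\omega$. Fix a $T$-invariant smooth metric on the $\mathbb Q$-line bundle $K_X$, with curvature $\theta$. The latter defines a finite measure $\mu$ with $dd^c\log\mu=\theta$ on $X^\circ$. Put
$$V=\int\omega^n,\quad \omega_u=\omega+dd^cu,\quad \mathrm{MA}(u)=V^{-1}\omega_u^n,\quad \bar s=-nV^{-1}\int\theta\wedge\omega^{n-1}.$$

A *singular extremal metric relative to $T$* is a current $\omega_u$, with $u$ bounded, $T$-invariant and $\omega$-psh, which is a smooth Kähler metric on $X^\circ$ and satisfies there
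$$\mathrm{Scal}(\omega_u)=\ell(m_u),\qquad \int\ell(m_u)\,\mathrm{MA}(u)=\bar s .$$
Here $m_u$ is the moment map and $\ell$ is an affine function on $\mathfrak t^*$. The metric has *bounded density* if $\mathrm{MA}(u)\le C\mu$. This is automatic for smooth metrics, orbifold metrics and singular Kähler–Einstein metrics.

Let $F_T$ be the relative Donaldson–Futaki invariant of [SS]. We call $(X,L)$ *K-polystable relative to $T$* if $F_T\ge0$ on all normal ample $T$-equivariant test configurations, with equality only for products. Normality is the standard correction due to Li–Xu [LX].

**Theorem A.** *If a polarised klt variety $(X,L)$ has a singular extremal metric relative to $T$ of bounded density, then it is K-polystable relative to $T$.*

In particular, a singular cscK metric of bounded density implies K-polystability, with no equivariance assumption.

Theorem A follows from the next result. Let $\mathcal E^{1,T}$ be the space of $T$-invariant finite energy potentials and $M_\ell$ the relative Mabuchi functional (see §2).

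**Theorem B.**

1. *The potential of a singular extremal metric of bounded density minimises $M_\ell$ on $\mathcal E^{1,T}$.*
2. *Suppose $M_\ell$ has a minimiser $u\in\mathcal E^{1,T}$. Then the minimisers form a single $G$-orbit, $G$ is reductive, and for some $\delta>0$*
$$M_\ell(v)\ge M_\ell(u)+\delta\Big(\inf_{g\in G}d_1(u,g^*v)-1\Big)\qquad\text{for all } v\in\mathcal E^{1,T}.$$
3. *If $M_\ell$ has a bounded minimiser, then $(X,L)$ is K-polystable relative to $T$.*

The key step is the following theorem, which to my knowledge is new even for smooth $X$.

**Theorem C.** *Let $(u_t)_{0\le t\le1}$ be a finite energy geodesic along which the K-energy is finite and affine. Suppose that $\mathrm{MA}(u_t)$ has almost everywhere positive density for $0<t<1$. Then there is a holomorphic one-parameter subgroup $(g_\tau)_{\tau\in\mathbb C}$ of $\operatorname{Aut}(X,L)$ with $u_{\operatorname{Re}\tau}=g_\tau^*u_0$ for $0\le\operatorname{Re}\tau\le1$.*

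Berman's example [B2] shows that the positivity hypothesis cannot be dropped. L. Li [Li] proved strict convexity for $C^{1,\bar1}$ geodesics on manifolds under additional hypotheses.

Liu's theorem [Liu] says that, for $n\geq 2$, coercivity of the K-energy modulo automorphisms yields a singular cscK metric that minimises it. Combined with Theorem B for trivial $T$, this gives Tian's properness conjecture on klt varieties in the following form.

**Corollary D.** *For $n\ge2$ the following are equivalent:*

- *the K-energy has a finite energy minimiser;*
- *it is coercive modulo $\operatorname{Aut}^0(X,L)$;*
- *it is minimised by a singular cscK metric.*

*In that case every minimiser is a singular cscK metric, and $(X,L)$ is K-polystable.*

Only this corollary uses the preprint [Liu]. I do not know whether the density bound can be removed from Theorem A. By Theorem B(3), it is unnecessary for metrics already known to be minimisers.

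## 2. Preliminaries

Fix a log resolution $\pi:Y\to X$ that is an isomorphism over $X^\circ$, a Kähler form $\omega_Y$, and a smooth volume form $dV_Y$. We omit $\pi^*$ from the notation. Then
$$\mu=e^{p-q}\,dV_Y,$$
where $p,q$ are quasi-psh functions with logarithmic poles along effective exceptional $\mathbb Q$-divisors. Write $dd^cp=[P]-\theta_P$ with $\theta_P$ smooth. The klt condition says that $e^{p-q}\in L^a$ for some $a>1$.

Fix an $\omega$-psh function $\psi\le0$ with analytic singularities that is smooth on $X^\circ$ and tends to $-\infty$ along $X\setminus X^\circ$.

On the finite energy space $(\mathcal E^1,d_1)$, and for a smooth closed form $\alpha$, set
$$E(u)=\frac1{(n+1)V}\sum_{i=0}^n\int u\,\omega_u^i\wedge\omega^{n-i},\qquad E^\alpha(u)=\frac1V\sum_{i=0}^{n-1}\int u\,\alpha\wedge\omega_u^i\wedge\omega^{n-1-i}.$$
Thus
$$E^\omega(u)=(n+1)E(u)-\int u\,\mathrm{MA}(u).\tag{1}$$
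If $\mathrm{MA}(u)=e^{f_u}\mu$, put $\mathrm{Ent}(u)=\int f_u\,\mathrm{MA}(u)$. Otherwise put $\mathrm{Ent}(u)=+\infty$.

We use the following standard facts. See [BBEGZ, GZ] for (F1) and (F2), [D, DG] for $d_1$ and (F3), and [BW, HL, BJT] for (F4).

**(F1)** We have $E(u)-E(v)\le\int(u-v)\mathrm{MA}(v)$, and $d_1(u,v)=E(u)-E(v)$ if $v\le u$. The functional $E^\alpha$ is continuous, and it is nondecreasing if $\alpha\ge0$. Both $E^\alpha(u)$ and $\int|u|\mathrm{MA}(v)$ are bounded on bounded sets. The operator $\mathrm{MA}$ is continuous into the weak topology of measures. The map $u\mapsto e^{-u}$ is continuous into $L^a(\mu)$ for every finite $a$. The comparison principle holds.

**(F2)** Every probability measure of finite entropy equals $\mathrm{MA}(u)$ for some $u\in\mathcal E^1$, unique up to a constant. This $u$ is bounded if the density on $Y$ lies in some $L^a$ with $a>1$. The sets $\{\mathrm{Ent}\le C,\ |\sup u|\le C\}$ are $d_1$-compact. If $\lambda>0$ and $\beta\neq0$ is a finite positive measure of finite entropy, then $\mathrm{MA}(u)=e^{\lambda u}\beta$ has a unique solution in $\mathcal E^1$, which decreases as $\beta$ increases.

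**(F3)** Let $\Sigma=\{0<\operatorname{Re}\tau<1\}$, and always write $t=\operatorname{Re}\tau$. The geodesic from $u_0$ to $u_1$ is the largest path with boundary values at most $u_0,u_1$ such that $(\tau,x)\mapsto u_t(x)$ is $\omega$-psh. It is a constant speed $d_1$-geodesic, and $E$ is affine along it. It depends monotonically and continuously on its endpoints.

**(F4)** For affine $\ell$, the measure $\ell(m_u)\mathrm{MA}(u)$ extends to a local, continuous operator $\mathrm{MA}_\ell$ on $\mathcal E^{1,T}$, with $|\mathrm{MA}_\ell|\le C_\ell\mathrm{MA}$. Its primitive $E_\ell$ is continuous, bounded on bounded sets, linear in $\ell$, and affine along geodesics, and $E_1=E$. If $\ell>0$ on the moment polytope, then $E_\ell$ is nondecreasing and $E_\ell(u)-E_\ell(v)\le\int(u-v)\mathrm{MA}_\ell(v)$.

Define
$$K=\mathrm{Ent}+E^\theta,\qquad M_\ell=K+E_\ell .$$
The K-energy is $K+\bar sE$.

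For $g\in\operatorname{Aut}(X,L)$, let $g^*u$ be the potential of the pulled-back metric on $L$. This action is isometric. For $g\in G$, the difference $M_\ell(g^*u)-M_\ell(u)$ is independent of $u$ (see [BJT, §3.8]), so it defines a homomorphism $G\to\mathbb R$. Hence $M_\ell$ is $G$-invariant whenever it is bounded below.

## 3. A Poisson inequality for truncated K-energies

The truncation below is due to Berman–Berndtsson [BB], and Chen–Li–Păun [CLP] used it along approximate geodesics. The new point is to let the truncating weight vary and to extract information from it.

Fix a smooth convex function $b$ such that
$$b(x)=\max(x,0)\ \text{ for }|x|\ge1,\qquad b(x)-b(-x)=x,\qquad b''>0\ \text{ on }(-1,1).$$
Put $\widetilde{\max}(x,y)=y+b(x-y)=x+b(y-x)$.

Let $k\geq0$. A *$k$-weight* is a smooth function $h$ on $\overline\Sigma\times U$, for some dense Zariski open $U\subset X^\circ$, which is bounded above and satisfies
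$$\theta+k\omega+dd^ch\ge0\quad\text{on }\Sigma\times U.$$
It extends to a quasi-psh function on $\Sigma\times Y$. It may depend on $\operatorname{Im}\tau$.

Take $\varepsilon\ge0$ so small that $e^{-\varepsilon\psi}\in L^2(\mu)$. Put $\nu=e^{-\varepsilon\psi}\mu$ and $\theta_\varepsilon=\theta+\varepsilon\omega$, and define
$$\mathcal K(\tau,u)=\int\widetilde{\max}(f_u+\varepsilon\psi,\ h_\tau-ku)\,\mathrm{MA}(u)+E^{\theta_\varepsilon}(u).$$
Let $\mathcal P[\,\cdot\,]$ denote the Poisson integral on $\Sigma$ of a bounded function on $\partial\Sigma$.

**Proposition 1.** *Let $u_t$ be a geodesic whose endpoints have finite entropy. Then every $u_t$ has finite entropy, and $\mathcal K(\tau):=\mathcal K(\tau,u_t)$ satisfies $\mathcal K\le\mathcal P[\mathcal K]$ on $\Sigma$.*

Write $\mathrm{MA}(u)=r\nu$ and $\sigma=e^{h_\tau-ku}$. The first term of $\mathcal K$ is
$$I(r,\sigma)=\int\big(r\log r+Q(r,\sigma)\big)d\nu,\qquad Q(r,\sigma)=r\,b\big(\log(\sigma/r)\big),$$
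where $Q(0,\sigma)=0$. The function $Q$ is continuous, uniformly Lipschitz in $\sigma$, and satisfies $0\le Q\le C\sigma$. The integrand of $I$ is convex in $r$, since its second derivative is $(b'+b'')(\log(r/\sigma))/r$.

**Lemma 2.** *Let the probability measures $r_j\nu$ converge weakly, let $\sigma_j\to\sigma$ in $L^1(\nu)$, and suppose $\liminf I(r_j,\sigma_j)<\infty$. Then the limit measure has the form $r\nu$, and*
$$I(r,\sigma)\le\liminf I(r_j,\sigma_j).$$
*If also $\int r_j\log r_j\,d\nu\to\int r\log r\,d\nu$, then $r_j\to r$ in $L^1(\nu)$ and $I(r_j,\sigma_j)\to I(r,\sigma)$.*

*Proof.* By the Lipschitz bound we may assume $\sigma_j=\sigma$. An entropy bound gives weak compactness in $L^1$. The functional $I(\cdot,\sigma)$ is convex, and it is lower semicontinuous on $L^1$ by Fatou's lemma. It is therefore weakly lower semicontinuous.

For the last claim put $r_j'=(r_j+r)/2$. Pinsker's inequality gives
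$$\|r_j-r\|_{L^1}^2\le C\int(r_j\log r_j+r\log r-2r_j'\log r_j')\,d\nu .$$
The right side tends to $0$ by lower semicontinuity of entropy. Dominated convergence then applies to $Q(r_j,\sigma)$. ∎

*Proof of Proposition 1.*

**Step 1: reduction of the endpoints.** By Lemma 2, (F1) and (F3), the inequality passes to limits in which the endpoints converge in $d_1$ and their entropies relative to $\nu$ converge. Here we use that the boundary values of $\mathcal K$ stay uniformly bounded, because $h$ is bounded above.

Truncate and renormalise the densities with respect to $dV_Y$. By (F2), we may then assume that $u_0,u_1$ are bounded and that $\mathrm{MA}(u_i)=e^{u_i}\gamma_i\,dV_Y$ with $\gamma_i$ bounded.

Next approximate $\gamma_i$, boundedly and almost everywhere, by smooth positive functions, and solve the corresponding equations. The mass normalisation bounds the suprema of the solutions. By compactness and uniqueness in (F2), the solutions converge to $u_i$. Their entropies converge by dominated convergence. So we may assume that $\gamma_0,\gamma_1$ are smooth and positive.

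**Step 2: smooth approximation.** Let $\omega_j=\omega+\omega_Y/j$, with volume $V_j$ and energies $E_j^\alpha$. By the Aubin–Yau theorem, the equations
$$(\omega_j+dd^c\varphi_i^j)^n=Ve^{\varphi^j_i}\gamma_i\,dV_Y\qquad(i=0,1)$$
have smooth solutions. By the comparison principle they decrease to $u_i$. Hence the $\omega_j$-geodesics joining them decrease to $u_t$.

Fix $j$ and $\delta>0$. By Chen's theorem [C] (see also [Bł]), there is a smooth path $\Phi(\tau,\cdot)=\varphi_t$ from $\varphi_0^j$ to $\varphi_1^j$ with
$$\Omega:=\omega_j+dd^c\Phi>0,\qquad c\,\omega_\varphi^n=\delta\,dV_Y.$$
Here $\omega_\varphi=\omega_j+dd^c\varphi_t$ and $c=\Phi_{\tau\bar\tau}-|\bar\partial_Y\Phi_\tau|^2_{\omega_\varphi}$. As $\delta\to0$, the path converges uniformly to the $\omega_j$-geodesic, and $\Omega$ stays bounded.

**Step 3: a pointwise inequality.** Let $Z$ be the lift of $\partial_\tau$ that is $\Omega$-orthogonal to the fibres, and put $\Upsilon=i\,d\tau\wedge d\bar\tau\wedge\omega_\varphi^n$. Traces and Laplacians in this step are fibrewise, with respect to $\omega_\varphi$. For a real $(1,1)$-form $\alpha$,
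$$\alpha\wedge\Omega^n=(\alpha_{Z\bar Z}+c\operatorname{tr}\alpha)\,\Upsilon .$$

Let $\kappa=dd^c\log\omega_\varphi^n$, computed on $\Sigma\times Y$. At a given point, choose normal coordinates on the fibre such that a local potential $\Psi$ of $\Omega$ has $\Psi_{\tau\bar i}=0$. Then
$$\kappa_{Z\bar Z}=\sum\Psi_{\tau\bar\tau i\bar i}-\sum|\Psi_{\tau i\bar l}|^2=\Delta c+\sum|\Psi_{\tau\bar i\bar l}|^2\ge\Delta c .$$
Write $\omega_\varphi^n=e^A dV_Y$, so that $c=\delta e^{-A}$. Then
$$\Delta c+c\operatorname{tr}\kappa=c|\partial_Y A|^2-c\operatorname{tr}\mathrm{Ric}(dV_Y).$$
Consequently
$$\kappa\wedge\Omega^n\ge-Cc\,(\operatorname{tr}\omega_Y)\,\Upsilon.\tag{2}$$

Put $f=\log(V_j^{-1}\omega_\varphi^n/\nu)$ and $\tilde h=h-k\Phi$. The function
$$W=\widetilde{\max}(f,\tilde h)+p=\widetilde{\max}(A-\log V_j+q+\varepsilon\psi,\ \tilde h+p)$$
is quasi-psh on $\Sigma\times Y$. On $\Sigma\times U$ we have
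$$\theta_\varepsilon+dd^cf\ge\kappa,\qquad \theta_\varepsilon+dd^c\tilde h\ge-k\Omega.$$
Convexity of $b$ and (2) give
$$(\theta_\varepsilon+\theta_P+dd^cW)\wedge\Omega^n\ge-\big(C\,b'(f-\tilde h)\,c\operatorname{tr}\omega_Y+k(n+1)c\big)\Upsilon.\tag{3}$$
Since $W$ is quasi-psh and $\Omega$ is smooth and positive, the left side puts nonnegative mass on the complement of $\Sigma\times U$. So (3) holds on all of $\Sigma\times Y$.

**Step 4: integration.** Put
$$\mathcal N(\tau)=V_j^{-1}\int_YW\omega_\varphi^n+E_j^{\theta_\varepsilon+\theta_P}(\varphi_t).$$
This function is bounded and continuous on $\overline\Sigma$. The current $dd^c\mathcal N$ is $V_j^{-1}$ times the fibre integral of the left side of (3). Since $\Omega$ is bounded independently of $\delta$,
$$\mathcal N_{\tau\bar\tau}\ge-e_\delta(\tau),\qquad e_\delta=C_j\Big(\delta+\int_Yc\,b'(f-\tilde h)\,dV_Y\Big).$$

The function $c$ is bounded independently of $\delta$. Where $b'(f-\tilde h)\ne0$ we have $f>\tilde h-1$, and so $c\le C_j\delta\,e^{q-p-h}$. Therefore $e_\delta\to0$ boundedly and pointwise. The Green function of $\Sigma$ is integrable, so at each $\tau$,
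$$\mathcal N\le\mathcal P[\mathcal N]+o(1)\qquad(\delta\to0).\tag{4}$$

By integration by parts, the terms of $\mathcal N$ involving $p$ and $\theta_P$ add up to
$$V_j^{-1}\int_Y p\,\omega_j^n+V_j^{-1}\sum_{i=0}^{n-1}\int_P\varphi_t\,\omega_\varphi^i\wedge\omega_j^{n-1-i}.$$
The first term is constant and cancels in (4). The second is $O(\sup|\varphi_t|/j)$, because $P$ is exceptional and hence $P\cdot L^{n-1}=0$.

Now fix $\tau$ and let $j\to\infty$, with $\delta=\delta_j\to0$ sufficiently fast. The paths are then uniformly within $o(1)$ of a bounded sequence decreasing to $u_t$. By Bedford–Taylor theory, their Monge–Ampère measures and energies converge. At the endpoints the densities converge boundedly, so the entropies converge too. Lemma 2 and (4) give the proposition. ∎

Take $\varepsilon=0$, $k$ large, and $h$ a constant tending to $-\infty$. This recovers the known convexity of $K$, and hence of $M_\ell$, along geodesics.

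**Corollary 3.** *Under the hypotheses of Theorem C, for every $k$-weight $h$ the function*
$$N_h(\tau)=\int e^{h_\tau-ku_t}\,d\mu$$
*satisfies $N_h\le\mathcal P[N_h]$.*

*Proof.* Write $\mathrm{MA}(u_t)=\rho_t\mu$. Apply Proposition 1 with $\varepsilon=0$ to the weight $h-a$, where $a\in\mathbb R$. Since $K(u_t)$ is affine, it cancels. So the function
$$\tau\mapsto\int Q(\rho_t,e^{h_\tau-a-ku_t})\,d\mu$$
is at most its Poisson integral. Multiply by $e^a$ and integrate in $a$, using
$$\int_{\mathbb R}Q(\rho,e^{-a}\sigma)e^a\,da=c_b\,\sigma\,\mathbf 1_{\{\rho>0\}},\qquad c_b=\int_{\mathbb R} b(y)e^{-y}dy\in(0,\infty).$$
At interior points the indicator equals $1$ almost everywhere. On $\partial\Sigma$ it is at most $1$. ∎

## 4. Proof of Theorem C

Fix an integer $k$ so large that $R=H^0(X^\circ,K_X+kL)$ embeds $X^\circ$ as a locally closed subvariety of projective space.

For $0\ne s\in R$, the reference metric on $L$ gives a volume form $|s|^2$. The function $\log(|s|^2/\mu)$ is a $k$-weight. It is bounded above because a power of $s$ extends to a section of a line bundle on $X$. In particular $s$ is square integrable, so $R=H^0(Y,K_Y+kL)$.

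By (F1), the Hermitian forms
$$H_t(s)=\int|s|^2e^{-ku_t}$$
are finite and continuous on $[0,1]$.

**Step 1: the family $H_t$ is flat.** Choose a basis $s_0,\dots,s_N$ that is orthonormal for $H_0$ and orthogonal for $H_1$, and write $H_1(s_i)=e^{\lambda_i}$. Corollary 3, applied to $\log(|s_i|^2/\mu)-\lambda_it$, gives
$$H_t(s_i)\le e^{\lambda_it}.$$

We now use positivity of direct images, due to Berndtsson [Be], in the form valid for singular psh metrics [PTa; HPS, Theorem 21.1]. It says that $\log H_t^*(\eta)$ is convex in $t$ for every nonzero $\eta\in R^*$. For the dual basis this gives $H_t^*(s_i^*)\le e^{-\lambda_it}$. Hence
$$1=|s_i^*(s_i)|^2\le H_t^*(s_i^*)\,H_t(s_i)\le1.$$
Equality in Cauchy–Schwarz shows that the $s_i$ are $H_t$-orthogonal and that $H_t(s_i)=e^{\lambda_it}$. Thus
$$H_t=H_0(e^{t\Lambda}\cdot,\cdot),\qquad\Lambda s_i=\lambda_is_i.\tag{5}$$

**Step 2: a constant family of measures.** Let $\iota=[s_0:\dots:s_N]:X^\circ\to\mathbb P^N$ and $D_\tau=\operatorname{diag}(e^{-\lambda_i\tau/2})$. Define
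$$h_\tau=\log\frac{\sum e^{-\lambda_it}|s_i|^2}{\mu},\qquad \sigma_t=e^{h_\tau-ku_t}\mu,\qquad \beta_\tau=(D_\tau\circ\iota)_*\sigma_t .$$
By (5), every $\beta_\tau$ has mass $N+1$.

The form $\theta+k\omega+dd^ch$ is the pullback of the Fubini–Study form under $(\tau,x)\mapsto D_\tau\iota(x)$. Let $\chi\in C^\infty(\mathbb P^N,\mathbb R)$. Since the Fubini–Study form is strictly positive,
$$h+\log(1+\eta\,\chi\circ D_\tau\circ\iota)+at$$
is a $k$-weight for all small real $\eta$ and all real $a$. Put $y(\tau)=\int\chi\,d\beta_\tau$. Corollary 3 gives
$$e^{at}(N+1+\eta y)\le\mathcal P\big[e^{at}(N+1+\eta y)\big].\tag{6}$$

Taking $a=0$ and both signs of $\eta$, we get $y=\mathcal P[y]$. So (6) is an equality at $a=0$, and the $a$-derivatives of its two sides agree there. This gives $ty=\mathcal P[ty]$.

Both $y$ and $ty$ are therefore harmonic, which forces $\partial_ty=0$. Then $y$ is a bounded affine function of $\operatorname{Im}\tau$, so it is constant. As $\chi$ was arbitrary,
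$$\beta_\tau=\beta_0\qquad(\tau\in\overline\Sigma).\tag{7}$$

**Step 3: the automorphisms.** Let $X'$ be the closure of $\iota(X^\circ)$. The support of $\beta_\tau$ is $D_\tau X'$. By (7), the group $D_\tau$ preserves $X'$.

Its generator restricts to a vector field on the open subset $X^\circ\cong\iota(X^\circ)$ of $X'$, together with a lift to $\iota^*\mathcal O(1)=K_X+kL$. Using the canonical lift to $K_{X^\circ}$, we obtain a lift to $L$. By normality, the vector field and its lift extend over $X$. They generate a group $g_\tau\in\operatorname{Aut}(X,L)$ with
$$g_\tau^*s_i=e^{-\lambda_i\tau/2}s_i,\qquad \iota\circ g_\tau=D_\tau\circ\iota.$$

Now (7) says that $\sigma_t=g_\tau^*\sigma_0$, that is,
$$\sum e^{-\lambda_it}|s_i|^2e^{-ku_t}=\sum e^{-\lambda_it}|s_i|^2e^{-k\,g_\tau^*u_0}.$$
Hence $u_t=g_\tau^*u_0$. ∎

**Remark 4.** The algebraic representation of $\operatorname{Aut}^0(X,L)$ on $R$ has finite kernel, and the generator of $g_\tau$ acts by $-\Lambda/2$. By (5), the generator is therefore determined by any initial segment of the geodesic. If the geodesic is $T$-invariant, then $\Lambda$ commutes with $T$, so $g_\tau\in G$.

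## 5. Minimisers: proof of Theorem B(2)

**Proposition 5.** *If $u$ minimises $M_\ell$ on $\mathcal E^{1,T}$, then $\mathrm{MA}(u)$ has almost everywhere positive density.*

*Proof.* Choose $A>0$ with $\theta+A\omega\ge0$. Put $\mu'=e^{-Au}\mu$, a finite measure. For $v$ of finite entropy write $\mathrm{MA}(v)=r_v\mu'$, and put $r=r_u$. Then
$$\int r_v\log r_v\,d\mu'=\mathrm{Ent}(v)+A\int u\,\mathrm{MA}(v).$$
By (1),
$$E^\theta(v)=E^{\theta+A\omega}(v)-A(n+1)E(v)+A\int v\,\mathrm{MA}(v).$$
The functionals $E^{\theta+A\omega}$ and $E_{\ell+C}$, for large $C$, are nondecreasing. Using (F1), we find $\lambda>0$ such that every $T$-invariant $v\le u$ of finite entropy satisfies
$$0\le M_\ell(v)-M_\ell(u)\le\int(r_v\log r_v-r\log r)\,d\mu'+\lambda\int(u-v)\,r_v\,d\mu'.\tag{8}$$

**A competitor.** For $s>0$ put $\bar r=\max(r,s)$. We claim there is $v=v_s\in\mathcal E^{1,T}$ with
$$r_v=e^{\lambda(v-u)}\bar r,\qquad v\le u,\qquad d_1(u,v)\le s\,\mu'(X)/\lambda.\tag{9}$$

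Put $u^j=\max(u,-j)$, and use (F2) to solve $\mathrm{MA}(v^j)=e^{\lambda(v^j-u^j)}\bar r\mu'$. The solutions are $T$-invariant and decrease with $j$. By (F1) and Jensen's inequality,
$$E(u)-E(v^j)\le\int(u^j-v^j)\,\mathrm{MA}(v^j)\le\frac1\lambda\log\int\bar r\,d\mu'\le \frac{s\,\mu'(X)}\lambda .$$
So $v^j$ decreases to some $v\in\mathcal E^{1,T}$.

On each set $\{u>-a\}$, the densities converge by dominated convergence. The complement has $\mathrm{MA}(v^j)$-mass at most $C/a$, by (F1). This proves the equation in (9).

The comparison principle gives
$$\int_{\{u<v\}}e^{\lambda(v-u)}\bar r\,d\mu'\le\int_{\{u<v\}}r\,d\mu'.$$
Since $\bar r\ge r$ and $\bar r>0$, the set $\{u<v\}$ is null. Hence $v\le u$, and the distance bound follows. Finally, $v$ has finite entropy because $r_v\le\bar r$.

**The estimate.** Insert (9) into (8), and use $\int r_v\,d\mu'=\int r\,d\mu'=1$. We get
$$0\le\int\big(r_v\log(\bar r/s)-r\log(r/s)\big)d\mu'.$$
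Equivalently,
$$\int(\bar r-r_v)\log(\bar r/s)\,d\mu'\le\int_{\{0<r<s\}}r\log(s/r)\,d\mu'.$$
The right side is at most $s\,\mu'(0<r<s)$, which is $o(s)$ as $s\to0$. The integrand on the left is nonnegative. Hence
$$\int_{\{r\ge es\}}(\bar r-r_v)\,d\mu'=o(s).$$
By (9), $v_s\to u$ in measure, so also
$$\int_{\{r<es\}}(\bar r-r_v)\,d\mu'\le es\int\big(1-e^{\lambda(v_s-u)}\big)d\mu'=o(s).$$
Adding the last two estimates gives
$$s\,\mu'(r=0)\le\int(\bar r-r)\,d\mu'=\int(\bar r-r_v)\,d\mu'=o(s).$$
Therefore $\mu'(r=0)=0$. ∎

**Uniqueness.** By convexity, the geodesic between two minimisers consists of minimisers. By (F4), the K-energy is affine along it. Proposition 5, Theorem C and Remark 4 show that its endpoints lie in one $G$-orbit. Conversely, $G$ preserves $M_\ell$, so this orbit consists of minimisers.

**Reductivity.** The stabiliser $G_u$ of $u$ is closed and preserves the Hermitian form $\int|s|^2e^{-ku}$ on $R$. It is therefore compact, by Remark 4.

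Given $g\in G$, apply Theorem C to the geodesic from $u$ to $g^*u$. It gives $g^*u=\exp(\xi)^*u$ with $i\xi\in\operatorname{Lie}G_u$. Hence $G=G_u\exp(i\operatorname{Lie}G_u)$. So $G$ is the Zariski closure of a compact group, and is reductive.

**Coercivity.** We follow the argument of Darvas–Rubinstein [DR]. Let $d(v)$ be the distance from $v$ to the orbit of $u$. If no $\delta$ works, there are $v_j$ with $d(v_j)>1$ and
$$\frac{M_\ell(v_j)-M_\ell(u)}{d(v_j)}\to0.$$
After moving $v_j$ by $G$, we may assume $d_1(u,v_j)\le d(v_j)+\frac12$.

Let $w_j$ be the point at distance $1$ from $u$ on the geodesic to $v_j$. The triangle inequality gives $d(w_j)\ge\frac12$, and convexity gives $M_\ell(w_j)\to M_\ell(u)$. The entropies of the $w_j$ are bounded. By (F2), a subsequence converges to a minimiser $w$ with $d(w)\ge\frac12$. This contradicts uniqueness. ∎

## 6. Extremal metrics minimise: proof of Theorem B(1)

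The difficulty is to integrate by parts near the singular set. We use Proposition 1 with $\varepsilon>0$, which makes the relevant test function compactly supported in $X^\circ$.

Let $\omega_u$ be a singular extremal metric of bounded density. By truncating densities and using (F2), it suffices to prove $M_\ell(v)\ge M_\ell(u)$ for bounded $T$-invariant $v$ of finite entropy.

Let $u_t$ be the geodesic from $u$ to $v$, and write $\mathrm{MA}(u_t)=\rho_t\mu$. The quotients $w_t=(u_t-u)/t$ are uniformly bounded, and they decrease to a function $w$ as $t\downarrow0$. In this section, traces and Laplacians are taken with respect to $\omega_u$ on $X^\circ$.

**Lemma 6.** *Let $\alpha$ be a smooth real $(1,1)$-form on $Y$, let $0\le i<n$, and let $\ell'$ be affine. As $t\downarrow0$,*
$$\int w_t\,\alpha\wedge\omega_{u_t}^i\wedge\omega_u^{n-1-i}\to\int w\,\alpha\wedge\omega_u^{n-1},\qquad \frac{E_{\ell'}(u_t)-E_{\ell'}(u)}t\to\int w\,\mathrm{MA}_{\ell'}(u).$$

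*Proof.* Convexity of $K$ and lower semicontinuity give $\mathrm{Ent}(u_t)\to\mathrm{Ent}(u)$. So $\rho_t\to\rho_0$ in $L^1(\mu)$, by Lemma 2. The mixed Monge–Ampère inequality [Di] states that, for $0\le i\le n$,
$$V^{-1}\omega_{u_t}^i\wedge\omega_u^{n-i}\ge\rho_t^{i/n}\rho_0^{1-i/n}\mu .$$
The left side has mass $1$, so it converges to $\mathrm{MA}(u)$ in total variation. Thus, for continuous $\zeta$,
$$\int|w_t-\zeta|\,\omega_{u_t}^i\wedge\omega_u^{n-i}\to\int|w-\zeta|\,\omega_u^n.\tag{10}$$
The right side can be made arbitrarily small by the choice of $\zeta$.

Suppose $\alpha$ has compact support in $X^\circ$. Then $\pm\alpha\le C\omega_u$. By (10) we may replace $w_t$ and $w$ by $\zeta$, and the first claim follows from weak convergence.

For general $\alpha$, insert a cutoff $\eta\in C_c^\infty(X^\circ)$ with $0\le\eta\le1$. In the limit, the error is at most $C\int(1-\eta)\,\omega_Y\wedge\omega_u^{n-1}$. This is arbitrarily small, because the measure does not charge analytic sets.

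In the same way, (10) gives $\int w_t\,\mathrm{MA}_{\ell'}(u_t)\to\int w\,\mathrm{MA}_{\ell'}(u)$. For $\ell'>0$, the difference quotient of $E_{\ell'}$ lies between $\int w_t\,\mathrm{MA}_{\ell'}(u_t)$ and $\int w_t\,\mathrm{MA}_{\ell'}(u)$. The second claim follows by linearity in $\ell'$. ∎

Fix $k$ with $\theta+k\omega\ge0$, and use the constant weight $h=-1/\varepsilon$. Put
$$\mathcal M_\varepsilon=\mathcal K+E_\ell,\qquad x_t=\log\rho_t+\varepsilon\psi+ku_t+1/\varepsilon,\qquad x=x_0 .$$
By (1),
$$\mathcal M_\varepsilon(u_t)=\int b(x_t)\,\mathrm{MA}(u_t)+E^{\theta+(k+\varepsilon)\omega}(u_t)+E_{\ell-k(n+1)}(u_t)-1/\varepsilon .$$

The function $x$ is smooth on $X^\circ$. Since $\rho_0$ is bounded, $x\to-\infty$ at the singular set. So $a:=(b+b')(x)$ lies in $C_c^\infty(X^\circ)$. Convexity of $y\mapsto y\,b(\log y)$ gives
$$\rho_t\,b(x_t)\ge a\rho_t-b'(x)\,\rho_0\,e^{-k(u_t-u)},$$
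with equality at $t=0$. Also,
$$\frac1t\int a\,\big(\mathrm{MA}(u_t)-\mathrm{MA}(u)\big)=\frac1V\sum_{i=0}^{n-1}\int w_t\,dd^ca\wedge\omega_{u_t}^i\wedge\omega_u^{n-1-i}.$$
Proposition 1 and Lemma 6 now yield
$$\mathcal M_\varepsilon(v)-\mathcal M_\varepsilon(u)\ge\liminf_{t\downarrow0}\frac{\mathcal M_\varepsilon(u_t)-\mathcal M_\varepsilon(u)}t\ge\int w\,\Xi_\varepsilon\,\mathrm{MA}(u),\tag{11}$$
where
$$\Xi_\varepsilon=\Delta a+\Gamma+k\big(b'(x)-1\big)+\varepsilon\operatorname{tr}\omega,\qquad\Gamma=\operatorname{tr}(\theta+k\omega)+\ell(m_u)-kn .$$

We show that $\Xi_\varepsilon\to0$ in $L^1$. All integrals below are over $X^\circ$ against $\mathrm{MA}(u)$.

The function $\Gamma$ is integrable, and $\int\Gamma=0$. Since $\mathrm{Scal}(\omega_u)=-\Delta\log\rho_0-\operatorname{tr}\theta$, the extremal equation reads
$$\Delta x=-\Gamma+\varepsilon\Delta\psi.$$
Moreover $\int|\Delta\psi|\le2n$, because $\psi$ is $\omega$-psh. So, up to a term of $L^1$ norm $O(\varepsilon)$,
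$$\Xi_\varepsilon=(1-b'-b'')(x)\,\Gamma+k\big(b'(x)-1\big)+(b''+b''')(x)\,|\partial x|^2 .$$
The first two terms vanish on $\{x\ge1\}$.

For the third term put $B(y)=2b(y/2)$. Then $|b''+b'''|\le CB''$, and $B'=1$ on $[2,\infty)$. The function $B(x)$ has compact support, so $\int\Delta B(x)=0$. Hence
$$\int B''(x)|\partial x|^2=\int B'(x)\,\Gamma+O(\varepsilon)=\int\big(B'(x)-1\big)\Gamma+O(\varepsilon).$$
Altogether, with $C$ independent of $\varepsilon$,
$$\int|\Xi_\varepsilon|\le C\int_{\{x<2\}}(1+|\Gamma|)+C\varepsilon .$$
This tends to $0$, because $x\to+\infty$ pointwise on $X^\circ$ as $\varepsilon\to0$.

By dominated convergence, $\mathcal M_\varepsilon\to M_\ell$ at both $u$ and $v$. Since $w$ is bounded, (11) gives $M_\ell(v)\ge M_\ell(u)$. ∎

## 7. K-polystability: proof of Theorem B(3)

We follow the strategy of [B1, BDL]. Let $u$ be a bounded minimiser. Let $(\mathcal X,\mathcal L)\to\mathbb C_z$ be a normal ample $T$-equivariant test configuration, with $\mathbb C^*$-action $\alpha$. An equivariant projective embedding gives a ray $\varphi_t$ of $T$-invariant Fubini–Study potentials, where $t=-\log|z|^2\geq 0$.

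**The slope.** There are constants $c_0,c_1>0$, depending only on $(X,L)$, such that
$$\lim_{t\to\infty}\frac{M_\ell(\varphi_t)}t=c_0F_T(\mathcal X,\mathcal L)-c_1\,(\mathcal X_0-\mathcal X_{0,\mathrm{red}})\cdot\mathcal L^n.\tag{12}$$
Indeed, for the K-energy and the ordinary Donaldson–Futaki invariant $F$, this is the slope formula for klt varieties [BHJ2, §4], combined with the comparison of $F$ and the non-Archimedean K-energy in [BHJ1].

The remaining part of $M_\ell$ is $E_{\ell-\bar s}$. The function $\ell-\bar s$ has mean zero, because $M_\ell$ is invariant under adding constants. The $t$-derivative of $E_{\ell-\bar s}(\varphi_t)$ is the integral over $\mathcal X_z$ of a product of two Hamiltonians, and it converges to the same integral over the cycle $\mathcal X_0$. By [Do, Proposition 3] and polarisation, the limit is the inner product $\langle\alpha,\xi\rangle$ of [SS]. Here $\xi\in\mathfrak t$ is a fixed multiple of the linear part of $\ell$.

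On products generated by $T$ the total slope is zero, by $G$-invariance. So $c_0F+\langle\cdot,\xi\rangle$ vanishes on $\mathfrak t$, and it therefore equals $c_0F_T$. This proves (12).

Since $M_\ell$ is bounded below, (12) gives $F_T\ge0$. Suppose now that $F_T=0$. Then the slope is zero and $\mathcal X_0$ is generically reduced. As $\mathcal X$ is normal, $\mathcal X_0$ is reduced.

**A ray of minimisers.** By [B1, Proposition 2.7], there is a geodesic ray that differs from $\varphi_t$ by a uniformly bounded function. Let $(u^j_t)_{0\le t\le j}$ be the geodesic from $u$ to $\varphi_j$. Comparison with that ray gives $|u_t^j-\varphi_t|\le C$, uniformly in $j$ and $t$. For fixed $t$, convexity gives
$$M_\ell(u_t^j)-M_\ell(u)\le\frac tj\big(M_\ell(\varphi_j)-M_\ell(u)\big)\to0 .$$
By (F2), (F3) and a diagonal argument, a subsequence converges to a geodesic ray $u_t$ of minimisers, with $u_0=u$ and $|u_t-\varphi_t|\le C$.

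Apply Proposition 5 and Theorem C on each interval $[0,j]$. By Remark 4, we obtain a single one-parameter subgroup $g_\tau$ of $G$ with $u_{\operatorname{Re}\tau}=g_\tau^*u$ for all $\operatorname{Re}\tau\ge0$.

**The configuration is a product.** For sufficiently divisible $m$, let $R_m=H^0(X,mL)$. For $0\ne s\in R_m$, let $\bar s$ be its $\alpha$-invariant extension to $\mathcal X\setminus\mathcal X_0$. Let $\lambda(s)$ be the largest integer $\lambda$ such that $z^{-\lambda}\bar s$ extends over $\mathcal X$. The filtration $\mathcal F^\lambda R_m=\{s:\lambda(s)\ge\lambda\}\cup\{0\}$ determines $(\mathcal X,\mathcal L)$ through its Rees algebra [BHJ1].

Because $\mathcal X_0$ is reduced, $z^{-\lambda(s)}\bar s$ is nonzero at some point of $\mathcal X_0$. Hence, as $t\to\infty$,
$$e^{-\lambda(s)t}\asymp\sup_X|s|^2e^{-m\varphi_t}\asymp\sup_X|s|^2e^{-mu_t}=\sup_X|g_{-t}^*s|^2e^{-mu}.\tag{13}$$

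For imaginary $\tau$, the automorphism $g_\tau$ fixes $u$, so it preserves the norm on the right of (13). It follows that $R_m=\bigoplus_{w\in\mathbb R}R_{m,w}$, where $g_{-t}^*$ acts on $R_{m,w}$ by $e^{-wt/2}$.

By (13), $\lambda(s)$ is the smallest $w$ occurring in $s$. So all the weights $w$ are integers, and
$$\mathcal F^\lambda R_m=\bigoplus_{w\ge\lambda}R_{m,w}.$$
This grading is multiplicative, so it defines a $\mathbb C^*$-action. The filtration above is that of the corresponding product configuration. Hence $(\mathcal X,\mathcal L)$ is a product.

This completes the proof of Theorem B, and with it the proof of Theorem A. ∎
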